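\documentclass[11pt, oneside]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Om}{\Omega}
\newcommand{\De}{\Delta}
\newcommand{\nb}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\JJ}{\mathbf{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
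\newcommand{\cK}{\mathcal{K}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}

\title{Nonuniqueness for the stationary Navier--Stokes equations with small forces in critical weak spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stationary Navier--Stokes equations with a force $\div F$ on $\R^n$ or on a smooth exterior domain. For $F$ small in $L^{n/2,\infty}$, Kozono and Yamazaki constructed a small solution with $u\in L^{n,\infty}$ and $\nb u\in L^{n/2,\infty}$. It has been an open problem whether this is the only solution in that class. We show that the answer is negative for $n=3$. On every such domain, there are arbitrarily small $F\in L^{3/2,\infty}$ that admit a second, arbitrarily large solution in the same class. This solution is smooth except at one point, and on $\R^3$ it is discretely self-similar. It consists of many thin swirling Landau jets, whose loss of momentum is compensated by means of an elliptic equation with a large drift. We also show that the answer is positive for $n=4$.

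{\it Keywords}: stationary Navier--Stokes equations, weak Lebesgue spaces, nonuniqueness, Landau solutions

{\it Mathematics Subject Classification (2020)}: 35Q30, 76D05, 35A02
\end{abstract}

\section{Introduction}\label{Sec1}

Let $\Om$ be $\R^n$ or an exterior domain in $\R^n$ with smooth boundary, $n\ge3$. This paper is concerned with uniqueness for the problem
\begin{equation}\label{NS}
\left\{\begin{array}{rl}
-\De u+\div(u\otimes u)+\nb p=\div F,\quad \div u=0 &\text{in }\Om,\\[3pt]
u=0&\text{on }\pd\Om,
\end{array}\right.
\end{equation}
where $F$ is a given matrix field. The equations keep their form when $u$ and $F$ are replaced by $\lambda u(\lambda x)$ and $\lambda^2F(\lambda x)$. It is therefore natural to take $F$ in the weak Lebesgue space $L^{n/2,\infty}(\Om)$ and to look for $u$ in
\[
X^{n,\infty}(\Om)=\{u\in L^{n,\infty}(\Om;\R^n):\nb u\in L^{n/2,\infty}(\Om)\}.
\]
Kozono--Yamazaki \cite{KY} proved that there are $\e_0,C>0$, depending only on $\Om$, such that \eqref{NS} has a weak solution $u_0$ with
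\begin{equation}\label{KYest}
\|u_0\|_{X^{n,\infty}(\Om)}\le C\|F\|_{L^{n/2,\infty}(\Om)}\qquad\text{whenever }\|F\|_{L^{n/2,\infty}(\Om)}\le\e_0 .
\end{equation}
There is no other \emph{small} solution. Uniqueness is also known among solutions of finite energy that obey the energy inequality \cite{KY2}, and among solutions that belong in addition to $L^r$ for some $r>n$ \cite{Na}. Whether $u_0$ is the only solution in $X^{n,\infty}(\Om)$ has remained open.

This question motivated the work of Kim--Tsai \cite{KT}. They related it to uniqueness for the linear problem
\begin{equation}\label{LS}
-\De v+\div(v\otimes\bb)+\nb p=\div F,\quad \div v=0\ \text{ in }\Om,\qquad v=0\ \text{ on }\pd\Om,
\end{equation}
with a large divergence-free drift $\bb\in X^{n,\infty}(\Om)$, and they proved the corresponding uniqueness theorem for scalar equations \cite[Theorem 2.5]{KT}. Gradient estimates for \eqref{LS} on bounded domains were later obtained by Chernobai--Tsai \cite{CT}.

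For $n=3$, the class $X^{3,\infty}$ allows point singularities of infinite energy. The classical example is due to Landau \cite{La}.

\begin{example}\label{Landau}
For $\alpha>0$ and $e\in S^2$, let $h(\si)=2(\cosh\alpha-\sinh\alpha\; e\cdot\si)^{-2}$ on $S^2$. Then
\[
u(r\si)=r^{-1}\big(\nb_{S^2}\log h+(h-2)\si\big)
\]
belongs to $X^{3,\infty}(\R^3)$ and solves the Navier--Stokes equations with a point force at the origin. For large $\alpha$, it is a thin jet in the direction $e$.
\end{example}

A large Landau solution needs a large force, so it does not contradict uniqueness for small $F$. \v{S}ver\'ak \cite{Sv} showed that there are no other nonzero $(-1)$-homogeneous solutions that are smooth on $\R^3\setminus\{0\}$. He asked whether the same is true under the mere bound $|u|\le C/|x|$. Small solutions are well understood \cite{KK,KS,MT,JS}, and there are partial results on large ones \cite{KwT,SZ}. In rougher classes, nontrivial stationary solutions without force have been constructed by Luo \cite{Lu} in $L^2$ for $n\ge4$, by Zhao \cite{Zh} in $L^2(\R^3)$, and by Cheskidov--Hou \cite{CH} and Fujii \cite{Fu} in Besov spaces of negative order. To our knowledge, none of these constructions reaches $L^{3,\infty}$.

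\medskip

Our main result is that \emph{uniqueness fails for $n=3$}, however small the threshold for the force is taken (Theorem \ref{th1}). We now outline the construction.

First, we let $N+1$ thin Landau jets issue from the origin, with momenta that add up to zero. Seen from outside, each jet is a line sink of strength $8\pi$, and we let it carry a circulation as well. If the jets are very strong, then their momenta vary slowly with $\log|x|$, at rates determined by a homogeneous outer flow. Moreover, the circulations can be changed at will by arbitrarily small forces. This reduces the problem to finding a closed loop of approximate outer flows along which the rates have almost zero mean (Proposition \ref{glue}).

The obstacle is that in an irrotational outer flow every jet loses momentum as $|x|$ grows, at a rate that is not small. To produce a gain, we use the fact that a large force and its reaction have small critical norm together, provided that they act at nearby points. We push a jet outward and push the fluid next to it inward. Normally the jet would swallow this fluid and nothing would be gained. We therefore arrange swirling jets in the form of nozzles, which carry the fluid away from an extremely small scale. There it forms a backflow strong enough to overcome the suction of the jets. This step is governed by a scalar elliptic equation with a large drift, for which the maximum principle is available (Proposition \ref{disc}).

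Finally, we continue the backflow to an outer flow on the whole sphere (Proposition \ref{gain}). We alternate it with irrotational flows whose circulations cancel, on average, the mutual attraction of the jets.

Several ingredients come from earlier work. The equations for homogeneous flows on $S^2$ and the relation of Landau solutions to the Liouville equation are taken from \cite{Sv}. The slow loss of momentum of a jet through the flow it induces was found by Schneider \cite{Sc}, for a jet issuing from a wall. The Riccati equation for axisymmetric homogeneous flows goes back to Slezkin; see \cite{LLY}. The averaging along a loop is the usual relaxation device of control theory.

\medskip

In contrast, a short interpolation argument shows that for $n=4$ uniqueness holds, both for \eqref{LS} and for \eqref{NS} with small $F$ (Theorem \ref{th3}).

\medskip

Section \ref{Sec2} contains the statements, and Section \ref{Sec3} collects facts about the equations in spherical variables. The reduction to outer flows is carried out in Section \ref{Sec4}. Sections \ref{Sec5} and \ref{Sec6} construct the outer flow that gains momentum. The theorems are proved in Section \ref{Sec7}.

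\section{Main results}\label{Sec2}

We write $(\nb u)_{ij}=\pd_ju_i$, $(v\otimes \bb)_{ij}=v_ib_j$, and $(\div F)_i=\sum_j\pd_jF_{ij}$. The space $X^{n,\infty}$ carries the quasi-norm $\|u\|_{L^{n,\infty}}+\|\nb u\|_{L^{n/2,\infty}}$.

\begin{definition}
A \emph{weak solution} of \eqref{LS} is a divergence-free field $v\in X^{n,\infty}(\Om)$ with zero trace on $\pd\Om$ such that
\[
\int_\Om(\nb v-v\otimes\bb+F):\nb\phi\,dx=0
\]
for all divergence-free $\phi\in C_c^\infty(\Om;\R^n)$. A weak solution of \eqref{NS} is a weak solution $u$ of \eqref{LS} with $\bb=u$.
\end{definition}

\begin{theorem}\label{th1}
Let $\Om$ be $\R^3$ or a smooth exterior domain in $\R^3$. For all $\e>0$ and $H>0$, there exist a matrix field $F$ and a weak solution $u\in X^{3,\infty}(\Om)$ of \eqref{NS} such that
\[
\|F\|_{L^{3/2,\infty}(\Om)}\le\e\quad\text{and}\quad\|u\|_{L^{3,\infty}(\Om)}\ge H .
\]
Moreover, $u$, $p$, and $F$ are smooth except at one point $x_0\in\Om$, and $|u|^2+|\nb u|+|p|+|F|$ is bounded by a multiple of $|x-x_0|^{-2}$. In particular, there are arbitrarily small $F\in L^{3/2,\infty}(\Om)$ for which \eqref{NS} has at least two weak solutions in $X^{3,\infty}(\Om)$.
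\end{theorem}

This is deduced from the following result, in which a point force may be prescribed too.

\begin{theorem}\label{th2}
Let $\e>0$, $H>0$, and $\cc\in\R^3$. Then there exist $\lambda>1$ and smooth $u$, $p$, $F$ on $\R^3\setminus\{0\}$ with the following properties:
\begin{enumerate}[(i)]
\item $u(x)=\lambda u(\lambda x)$, $p(x)=\lambda^2p(\lambda x)$, and $F(x)=\lambda^2F(\lambda x)$;
\item $-\De u+\div(u\otimes u)+\nb p=\cc\,\delta_0+\div F$ and $\div u=0$ in $\mathcal D'(\R^3)$;
\item $\|F\|_{L^{3/2,\infty}(\R^3)}\le\e$, while $\|u\|_{L^{3,\infty}(B_R(0))}\ge H$ for every $R>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem \ref{th1} shows that there is no a priori estimate for \eqref{NS} in $X^{3,\infty}$, even for small data. It also shows that the extra integrability in the uniqueness theorem of \cite{Na} cannot be omitted.
\end{remark}

\begin{remark}
We do not obtain a nonzero solution with $F=0$, and we do not answer the question of \v{S}ver\'ak. Our construction gives no upper bound for $u$ as $\e\to0$.
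\end{remark}

In four dimensions the situation is the opposite.

\begin{theorem}\label{th3}
Let $\Om$ be $\R^4$ or a smooth exterior domain in $\R^4$.
\begin{enumerate}[(i)]
\item For every divergence-free $\bb\in L^{4,\infty}(\Om;\R^4)$ and every $F\in L^{2,\infty}(\Om)$, the problem \eqref{LS} has exactly one weak solution $v$, and
\[
\|v\|_{X^{4,\infty}}\le C(\Om)\,(1+\|\bb\|_{L^{4,\infty}})^{1/2}\|F\|_{L^{2,\infty}} .
\]
\item There is $\e(\Om)>0$ such that \eqref{NS} has exactly one weak solution in $X^{4,\infty}(\Om)$ whenever $\|F\|_{L^{2,\infty}}\le\e(\Om)$.
\end{enumerate}
\end{theorem}

The case $n\ge5$ is not treated here.

\section{Preliminaries}\label{Sec3}

Differential operators applied to functions on $S^2$ are those of the round metric. For a tangent field $X$, we put
\[
X^\perp=\si\times X,\qquad \curl X=-\div(X^\perp),\qquad T_\ga X=X-\ga X^\perp\quad(\ga\in\R).
\]
In the plane, $\perp$ is the counterclockwise rotation by $\pi/2$. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

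\subsection{A negative norm on the sphere}

For a scalar or $\R^3$-valued distribution on $S^2$, let $\|\cdot\|_*$ be the norm dual to that of $W^{1,5/2}(S^2)$. Since $W^{1,5/2}(S^2)\subset C^{1/5}(S^2)$, we have, for tangent fields $X$, measures $\mathfrak m$, and $e\in S^2$,
\begin{equation}\label{star}
\begin{gathered}
\|\div X\|_*\le\|X\|_{L^{5/3}},\qquad \|\mathfrak m\|_*\le C|\mathfrak m|(S^2),\\
\|\mathfrak m-\mathfrak m(S^2)\delta_e\|_*\le C\int|\si-e|^{1/5}\,d|\mathfrak m| .
\end{gathered}
\end{equation}

\subsection{The equations in spherical variables}

Let $x=r\si$, $s=\log r$, and
\[
u=r^{-1}U(s,\si),\quad U=v+f\si,\quad p=r^{-2}P(s,\si),
\]
where $v$ is tangent to $S^2$. Put $\omega=\curl v$ and $B=P+\frac12|v|^2-f$. The condition $\div u=0$ reads
\begin{equation}\label{inc}
f_s+f+\div v=0 .
\end{equation}
Under this condition, $-\De u+\div(u\otimes u)+\nb p=r^{-3}\cN$, where the radial and tangential parts of $\cN$ are
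\begin{equation}\label{N}
\begin{aligned}
\cN_{\rm rad}&=-\De f+v\cdot\nb f-f^2-2f-2B+ff_s+(P-f-f_s)_s,\\
\cN_{\rm tan}&=\nb B+(\omega v-\nb\omega)^\perp+fv_s+(v-v_s+\nb f)_s .
\end{aligned}
\end{equation}
To check this, apply twice the formula $\curl u=r^{-2}[\omega\si+(v_s-\nb f)^\perp]$ and use $\nb_vv=\frac12\nb|v|^2+\omega v^\perp$.

Since $r^{-3}\cN$ is the divergence of $u\otimes u+pI-\nb u$, we have, for every spherical cap $D$ with outer conormal $\nu$ and for $D=S^2$,
\begin{equation}\label{flux}
\int_D\cN=\pd_s\int_D\cM+\int_{\pd D}\big((v\cdot\nu)U+P\nu-\pd_\nu U\big),\qquad \cM:=(f+1)U-U_s+P\si .
\end{equation}

\begin{lemma}\label{force}
Let $v,f,P$ be smooth, periodic in $s$, and satisfy \eqref{inc}. Assume that
\begin{equation}\label{small}
\|\cN(s)\|_*+\Big|\int_{S^2}\cM(s)-\cc\Big|\le\e\quad\text{for all }s .
\end{equation}
Then there is a smooth $F$ on $\R^3\setminus\{0\}$ such that (i) and (ii) of Theorem \ref{th2} hold and $\|F\|_{L^{3/2,\infty}}\le C\e$, where $C$ is an absolute constant.
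\end{lemma}

\begin{proof}
Let $m(s)=\int_{S^2}\cM$, so that $m'=\int_{S^2}\cN$ by \eqref{flux}. Define $F=r^{-2}G$, where
\[
G=\nb\De^{-1}\Big(\cN-\frac{m'}{4\pi}\Big)+\frac{m-\cc}{4\pi}\otimes\si
\]
and $\nb\De^{-1}$ acts on each Cartesian component. Then $u\otimes u+pI-\nb u-F$ is divergence-free for $x\ne0$. It is $O(r^{-2})$, and its flux through every sphere $|x|=r$ is $\cc$. This gives (ii), and (i) follows from periodicity.

By the Calder\'on--Zygmund estimate on $S^2$, we have $\|G(s)\|_{L^{5/3}}\le C\e$. Hence for $t>0$,
\[
|\{|F|>t\}|\le\int_0^\infty r^2\min\Big\{4\pi,\Big(\frac{C\e}{tr^2}\Big)^{5/3}\Big\}\,dr\le C(\e/t)^{3/2}.\qedhere
\]
\end{proof}

\subsection{Landau jets}

For $J\in\R^3\setminus\{0\}$, write $J=\frac{32\pi}3\sinh(2\alpha)\,e$ with $\alpha>0$ and $e\in S^2$. Let $h=h[J]$ be the function in Example \ref{Landau}. Direct calculations give
\begin{equation}\label{h}
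\int_{S^2}h=8\pi,\qquad\int_{S^2}h^2\si=J,\qquad-\De\log h=h-2 .
\end{equation}
If $J$ depends on $s$, then
\begin{equation}\label{hs}
h_s+\div(hX)=0,\qquad X:=(e\times e_s)\times\si+\alpha_s\nb(e\cdot\si).
\end{equation}

\section{Slowly modulated systems of jets}\label{Sec4}

Fix distinct points $e_0,\dots,e_N\in S^2$ such that $\sum m_ie_i=0$ for some $m_i>0$. Put
\[
f_*=-2(N+1),\qquad G_i=-2\log(1-\si\cdot e_i),\qquad\text{so that }-\De G_i=8\pi\delta_{e_i}-2 .
\]

\begin{definition}
A \emph{state} is a quadruple $S=(f,B,\ga,a)$, where $f\in C(S^2)\cap W^{1,5/3}(S^2)$ has mean value $f_*$, $B\in\R$, and $\ga,a\in\R^{N+1}$ with $\sum\ga_i=0$. With $-\De\varphi=f-f_*$, we set
\[
v_S=\nb\varphi+\sum_iT_{\ga_i}\nb G_i,\qquad V_i=\Big(\nb\varphi+\sum_{j\ne i}T_{\ga_j}\nb G_j\Big)(e_i).
\]
The \emph{residual} and the \emph{rates} of $S$ are
\begin{align*}
\cR(S)&=-\De f+\div(fv_S)-2f-2B+\sum_ia_i\delta_{e_i},\\
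\Phi_i(S)&=\big(a_i+16\pi(1-\ga_i^2)\big)e_i+8\pi T_{\ga_i}V_i .
\end{align*}
\end{definition}

The states form an affine Banach space, on which $\|\cR\|_*$ and $\Phi_i$ are continuous. For every $\ga$, the \emph{irrotational state}
\begin{equation}\label{irrot}
f\equiv f_*,\qquad B=-f_*-\tfrac12f_*^2,\qquad a_i=8\pi f_*
\end{equation}
has $\cR=0$. Its rates satisfy $\Phi_i\cdot e_i=-16\pi(N+\ga_i^2)$. This is the loss of momentum mentioned in the introduction.

\begin{proposition}\label{glue}
Let $S_1,\dots,S_l$ lie in one connected component of $\{\|\cR\|_*<\e\}$. Assume that there are weights $\vartheta_j\ge0$ with sum one such that
\begin{equation}\label{mean}
\Big\|\sum_{i=1}^N\overline\Phi_i\,\delta_{e_i}\Big\|_*<\e,\qquad\text{where }\overline\Phi_i=\sum_j\vartheta_j\Phi_i(S_j).
\end{equation}
Let $\cc\in\R^3$. Then for all small $w>0$ there are smooth fields $v,\tilde f,P$, periodic in $s$, that satisfy \eqref{inc}, and satisfy \eqref{small} with $C\e$ in place of $\e$. Here $C$ is an absolute constant. Moreover, $\tilde f\ge cw^{-2}$ for $|\si-e_0|\le w$, with $c>0$ independent of $w$.
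\end{proposition}

\begin{proof}
\emph{Step 1: a loop of states.} The component is open and connected, so it contains a polygonal loop through $S_1,\dots,S_l$. Parametrize the loop by $t\in\R/\mathbb Z$ so that it rests at $S_j$ for a time close to $\vartheta_j$, and mollify in $t$ and $\si$. We obtain a loop $S(t)=(f,B,\ga,a)$, smooth in $(t,\si)$, such that $\|\cR(S(t))\|_*<\e$ and \eqref{mean} holds with $\overline\Phi_i$ redefined as $\int_0^1\Phi_i(S(t))\,dt$. In Steps 2--4, constants may depend on the points $e_i$ and on the loop, but not on $w$ or $t$.

\emph{Step 2: the ansatz.} Let $y_i:\R/\mathbb Z\to\R^3$ be smooth functions, to be chosen later, all of whose derivatives are bounded uniformly in $w$. Put
\[
t=ws,\qquad J_i=w^{-2}m_ie_i+w^{-1}y_i(t),\qquad h_i=h[J_i],
\]
and let $X_i$ be the field in \eqref{hs}. Note that $\pd_sJ_i=\dot y_i$, where the dot denotes $d/dt$. Fix $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$, and define
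\begin{align*}
\tilde f&=f+\sum_ih_i,& v^c&=\sum_i\nb^\perp\Big[\chi\Big(\frac{|\si-e_i|}{\sqrt w}\Big)V_i^\perp\cdot\si\Big],\\
\tilde B&=B-\sum_i\ga_i^2h_i,& v^0&=\nb\varphi+\sum_iT_{\ga_i}\nb\log h_i+v^c,\\
P&=\tilde B+\tilde f-\tfrac12|v|^2,& v&=v^0+v^1,\qquad v^1=\nb\varphi_s+\sum_ih_iX_i .
\end{align*}
By \eqref{h} and \eqref{hs}, we have $\div v^0=-\tilde f$ and $\div v^1=-\tilde f_s$. Hence \eqref{inc} holds. Also $\curl v^0=\sum\ga_ih_i+\omega^c$, where $\omega^c=\curl v^c$.

Let $\ell_i=w+|\si-e_i|$ and $\ell=\min_i\ell_i$. The axis of $h_i$ is $e_i+O(w)$, and its parameter $\alpha$ satisfies $\sinh\alpha\asymp1/w$. Therefore
\[
h_i\asymp w^2\ell_i^{-4},\qquad|\nb^{j+1}\log h_i|\le C_j\ell_i^{-1-j},\qquad|\nb^jX_i|\le C_jw^2,\qquad|\nb^jv^c|\le C_j\ell^{-j}
\]
for $j\ge0$. This proves the last assertion of the proposition, and it gives
\begin{equation}\label{sizes}
|\nb^j\tilde f|+|\nb^jP|\le C_j\ell^{-2-j},\quad|\nb^jv^0|\le C_j\ell^{-1-j},\quad|\nb^jv^1|\le C_jw\ell^{-1-j}.
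\end{equation}
All these fields are smooth functions of $\si$ and of the parameters $(t,y,\dot y)$. A unit change of $y_i$ moves the axis and $\alpha$ by $O(w)$, so the upper bounds persist under differentiation in the parameters. In particular, each derivative $\pd_s$ gains a factor $w$.

\emph{Step 3: the frozen equations.} Let $\cN^0$ be the expression \eqref{N} for the $s$-independent fields obtained by freezing $v^0,\tilde f,\tilde B$ at a given $t$. Put $W_i=v^0-T_{\ga_i}\nb\log h_i$. Since $h_iv^0-\nb h_i=h_iW_i-\ga_i\nb^\perp h_i$, we find
\begin{align*}
\cN^0_{\rm rad}&=-\De f+\div(fv^0)-2f-2B+\sum_i\big[\div(h_iW_i)-2(1-\ga_i^2)h_i\big],\\
\cN^0_{\rm tan}&=\sum_i\ga_ih_iW_i^\perp+(\omega^cv^0-\nb\omega^c)^\perp .
\end{align*}
Because $v^c(e_i)=-V_i$, we have $|W_i|\le C\ell_i$ for $|\si-e_i|\le\sqrt w$. Moreover, $W_i$ is bounded on a fixed neighborhood of $e_i$ and is $O(1/\ell)$ elsewhere. It follows that $|h_iW_i|\le Cw\ell^{-2}$. As $w\to0$, we thus have $h_iW_i\to0$, $\omega^c\to0$, and $v^0\to v_S$ in $L^{5/3}$. By \eqref{star}, $\|h_i-8\pi\delta_{e_i}\|_*\to0$.

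The field $\omega^cv^0$ is bounded in $L^1$ and supported within distance $2\sqrt w$ of the points $e_i$. Rescaling by $\sqrt w$, we see that its integral near $e_i$ tends to
\[
T_{\ga_i}\int_{\R^2}\De\big(\chi(|z|)V_i^\perp\cdot z\big)\,\frac{-4z}{|z|^2}\,dz=8\pi T_{\ga_i}V_i^\perp .
\]
Consequently, in the norm $\|\cdot\|_*$ and uniformly in $t$,
\begin{equation}\label{frozen}
\cN^0=\cR(S)\si-\sum_{i=0}^N\Phi_i(S)\delta_{e_i}+o(1).
\end{equation}

\emph{Step 4: the modulation.} We claim that $|\cN-\cN^0|\le Cw\ell^{-3}$. By \eqref{N} and \eqref{sizes}, this is clear for all terms except $\tilde f\tilde f_s+v^1\cdot\nb\tilde f$. Near $e_i$, the function $\tilde f-h_i$ is bounded in $C^1$, its $s$-derivative is $O(w)$, and $v^1=h_iX_i+O(w)$. Hence by \eqref{hs},
\[
\tilde f\tilde f_s+v^1\cdot\nb\tilde f=-h_i^2\div X_i+O(w\ell^{-3})=O(w\ell^{-3}),
\]
which proves the claim.

Choose fixed caps $D_i$, centered at $e_i$, with disjoint closures. By the claim and \eqref{star}, we have $\cN-\cN^0=\sum c_i\delta_{e_i}+o(1)$, where $c_i=\int_{D_i}(\cN-\cN^0)$. Applying \eqref{flux} to the full and to the frozen fields, we get
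\[
c_i=\pd_s\int_{D_i}\cM+O(w).
\]
On $D_i$ we have $\cM=h_i^2\si+T_{\ga_i}\nb h_i+O(\ell^{-2})$. The integral of $T_{\ga_i}\nb h_i$ over $D_i$ is $O(1)$, by an integration by parts. Outside the caps, $\cM=O(1)$. Thus \eqref{h} gives
\begin{equation}\label{E}
\int_{D_i}\cM=J_i+E_i,\qquad\int_{S^2}\cM=w^{-1}\sum_iy_i+E .
\end{equation}
Here $E_i$ and $E$ are smooth functions of $(t,y,\dot y,\ddot y)$, and they are $O(|\log w|)$ on bounded sets, together with all derivatives. Hence $c_i=\dot y_i+o(1)$. With \eqref{frozen}, we obtain
\begin{equation}\label{full}
\cN=\cR(S)\si+\sum_{i=0}^N(\dot y_i-\Phi_i(S))\delta_{e_i}+o(1).
\end{equation}

\emph{Step 5: the choice of $y$.} For $i\ge1$, let $y_i(t)=\int_0^t(\Phi_i(S)-\overline\Phi_i)$, which is periodic. Let $E^0(t)$ be the value of $E$ for the choice $y_0=-\sum_{i\ge1}y_i$. We finally take
\[
y_0=-\sum_{i\ge1}y_i+w(\cc-E^0).
\]
Then \eqref{E} shows that $\int_{S^2}\cM-\cc=O(w\log^2w)$ in $C^1(\R/\mathbb Z)$. In particular, $\int_{S^2}\cN=o(1)$ by \eqref{flux}. In \eqref{full}, the term $\cR(S)\si$ and the sum over $i\ge1$ have norm at most $C\e$, with $C$ absolute. Testing \eqref{full} with constants, we see that $|\dot y_0-\Phi_0(S)|\le C\e+o(1)$ as well. This proves \eqref{small} with $C\e$ for small $w$.
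\end{proof}

\section{An elliptic equation with a large drift}\label{Sec5}

In this section we work in the unit disc $\DD\subset\mathbb C=\R^2$, with variable $\zeta$. Let $k$ be a large integer. Constants are independent of $k$. A quantity is called \emph{negligible} if it is $O(k^{-A})$ for every $A$. Put
\[
L=\lceil\log^2k\rceil,\quad d_j=\frac{2^{-j}}{Lk}\ \ (0\le j\le L),\quad d=d_L,\quad\Gamma=k^2,\quad K=L^6k^2 .
\]
Note that $d$ is negligible. Let $\zeta_1,\dots,\zeta_N$, where $N=2k(L+1)$, be the points
\[
e^{2\pi il/k}\big(\tfrac14\pm id_j\big),\qquad0\le l<k,\quad0\le j\le L,
\]
and attach to each of them the number $\ga_i^*=\pm\Gamma$ with the same sign. The points with a given $l$ form the $l$-th \emph{nozzle}.

Let $\psi_r$ be a standard radial mollifier supported in $\{|\zeta|\le r\}$. Define
\[
\psi^i=\psi_{d/10}(\cdot-\zeta_i),\qquad g=L^8k^2\sum_l\psi_{d/L}\big(\cdot-\tfrac14e^{2\pi il/k}\big).
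\]
Let $\cK$ denote convolution with $\zeta/(2\pi|\zeta|^2)$. For a function $\rho$ on $\DD$, extended by zero, we set
\[
\bb[\rho]=\cK\rho-8\pi\sum_iT_{\ga_i^*}\cK\psi^i,\qquad q[\rho]=\frac1{2\pi}\int_\DD\rho-4N .
\]
Brackets $\av{\cdot}$ denote the average over rotations about the origin. Thus $\div\bb=\rho-8\pi\sum\psi^i$, and $\av{\bb\cdot\nu}=q$ on $\pd\DD$.

Given a continuous function $\beta\ge0$ on $[-k^3,k^3]\times[0,\infty)$ and $\tau\in[0,1]$, we consider the problem
\begin{equation}\label{PNP}
\left\{\begin{array}{ll}
-\De\rho+\bb[\rho]\cdot\nb\rho+\rho^2=\tau g&\text{in }\DD,\\[3pt]
\rho=\rho_0,\quad\av{\pd_\nu\rho}+\beta(q[\rho],\rho_0)\,\rho_0=0&\text{on }\pd\DD,
\end{array}\right.
\end{equation}
where $\rho_0$ is an unknown constant. For a solution, the current $\JJ=\rho\bb-\nb\rho$ satisfies
\begin{equation}\label{current}
\div\JJ=\tau g-8\pi\rho\sum_i\psi^i,\qquad j_0:=\av{\JJ\cdot\nu}|_{\pd\DD}=(q+\beta)\rho_0 .
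\end{equation}

\begin{proposition}\label{disc}
For large $k$, there is a connected set $\mathcal C\subset[0,1]\times C^1(\overline\DD)$ of solutions $(\tau,\rho)$ of \eqref{PNP} that contains $(0,0)$ and a point with $\tau=1$. On $\mathcal C$ we have
\[
0\le\rho\le2K,\qquad\|\nb\rho\|_{L^2(\DD)}\le k^3,
\]
and the quantities $\|\bb-\av\bb\|_{L^2(|\zeta|>1)}$ and $\|\JJ\cdot\nu-j_0\|_{H^{-1/2}(\pd\DD)}$ are negligible. All these statements are uniform in $\beta$.
\end{proposition}

The bound $\rho\le2K$ means that the sinks absorb at most $16\pi NK=O(L^7k^3)$, whereas $\int g=L^8k^3$. Hence almost all of the source leaves the disc when $\tau=1$. The bound comes from the following barrier.

\begin{lemma}\label{barrier}
For large $k$, there is a smooth function $\rho^+$ with $K\le\rho^+\le2K$, equal to $K$ near $\pd\DD$, such that
\[
-\De\rho^++\bb[\hat\rho]\cdot\nb\rho^++(\rho^+)^2\ge g\qquad\text{whenever }0\le\hat\rho\le2K .
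\]
\end{lemma}

\begin{proof}
Near the nozzle $l=0$, write $\zeta=\frac14+z$, $z=x+iy$, and $r=(x^2+d^2)^{1/2}$. We work in the region
\[
\mathcal W=\{|x|\le2d_0,\ |y|\le r/2\}.
\]
There $\operatorname{Re}(z^2+d_j^2)\ge\frac34(x^2+d_j^2)$ and $|z^2+d_j^2|\le\frac54(x^2+d_j^2)$. In particular $|z\pm id_j|\ge r/3$, so $\mathcal W$ does not meet the supports of the $\psi^i$. For the harmonic function
\[
\Psi=\sum_j\log\frac{|z+id_j|}{|z-id_j|},\qquad\pd_y\Psi=\sum_j\operatorname{Re}\frac{2d_j}{z^2+d_j^2},
\]
these inequalities give $\pd_y\Psi\asymp|\nb\Psi|\asymp1/r$ and $|\Psi|\asymp|y|/r$ in $\mathcal W$.

The vortices of this nozzle contribute $-4\Gamma\nb^\perp\Psi$ to $\bb=\bb[\hat\rho]$. Let $\bb'$ be the rest of $\bb$. The sinks of this nozzle contribute at most $CL/r$ to it, the other sinks at most $CNk$, and $\hat\rho$ at most $CK$. The vortices of the other nozzles come in opposite pairs and contribute at most $C\Gamma d_0k^2$. Since $r\le3d_0=3/(Lk)$, we get $|\bb'|\le C\Gamma/(L^2r)$.

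Choose $c_0>0$ such that $\Psi^2\ge c_0$ on $\mathcal W\cap\{|y|\ge r/4\}$, and put
\[
\phi=\frac{c_0}{4L}\operatorname{arsinh}\frac xd-\Psi^2,\qquad E=e^{L^2\phi},\qquad\Theta=\frac E{1+E}.
\]
Then $|\nb\phi|\le C/r$, $|\De\phi|\le C/r^2$, and $\bb\cdot\nb\phi\ge c\Gamma/(Lr^2)$. Let $\mathcal L=-\De+\bb\cdot\nb$. For large $k$ we obtain $\mathcal LE\ge cL\Gamma r^{-2}E$. By concavity, $\mathcal L\Theta\ge(1+E)^{-2}\mathcal LE\ge0$. On the disc $|z|\le d/L$, which carries the source, we have $E\asymp1$, and so $\mathcal L\Theta\ge cL\Gamma/d^2$.

Let $\chi_1=\chi(x/d_0)\chi(4y/r)$, with $\chi$ as in Section \ref{Sec4}. Then
\[
\mathcal L(\chi_1\Theta)\ge\chi_1\mathcal L\Theta-C\Gamma r^{-2}\Theta\,\mathbf 1_{\operatorname{supp}\nb\chi_1}.
\]
On $\operatorname{supp}\nb\chi_1$, either $r\ge d_0$ or $|y|\ge r/4$. In the second case $\phi\le-c_0/2$, so that $r^{-2}\Theta\le4^Le^{-c_0L^2/2}d_0^{-2}$. In both cases $r^{-2}\Theta\le d_0^{-2}$.

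Since $g\le CL^{10}k^2/d^2$, it follows that $\mathcal L(C_1L^9\chi_1\Theta)\ge g-CL^{11}k^4$ in $\mathcal W$ for a suitable constant $C_1$. Let $\rho^+$ be $K$ plus the sum of the $k$ rotated copies of $C_1L^9\chi_1\Theta$, which have disjoint supports. As $K^2=L^{12}k^4$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{disc}]
\emph{Step 1: existence.} Let $\hat\rho\in C(\overline\DD)$ be invariant under the rotation by $2\pi/k$, with $0\le\hat\rho\le2K$. Consider \eqref{PNP} with the drift $\bb[\hat\rho]$ and the coefficient $\beta(q[\hat\rho],\av{\hat\rho}|_{\pd\DD})$ frozen.

The comparison principle holds for nonnegative sub- and supersolutions of this problem that are constant on $\pd\DD$. Indeed, their difference has no positive interior maximum. A positive maximum on $\pd\DD$ would be attained at every boundary point, and then Hopf's lemma would contradict the averaged boundary condition.

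For each $\rho_0\in[0,K]$, the Dirichlet problem has a unique solution between $0$ and $\rho^+$. The quantity $\av{\pd_\nu\rho}+\beta\rho_0$ is continuous in $\rho_0$, nonpositive at $\rho_0=0$, and nonnegative at $\rho_0=K$. Hence the frozen problem has a unique nonnegative solution $\rho$. It has the same symmetry as $\hat\rho$, and $\rho\le2K$.

By $W^{2,4}$-estimates and uniqueness, the map $(\tau,\hat\rho)\mapsto\rho\in C^1(\overline\DD)$ is continuous and compact. It vanishes for $\tau=0$. We extend it to all symmetric $\hat\rho\in C(\overline\DD)$ by truncating $\hat\rho$ at $0$ and $2K$. By the Leray--Schauder theorem \cite{LS}, the fixed points of a compact homotopy with bounded range contain a continuum joining $\tau=0$ to $\tau=1$. This is our set $\mathcal C$.

\emph{Step 2: bounds away from the nozzles.} Let $Y(\rho)=(1+\rho)\log(1+\rho)-\rho$. We multiply the equation by $Y'(\rho)=\log(1+\rho)$. Using $\div\bb\le\rho$, $\av{\pd_\nu\rho}\le0$, and $q\ge-4N$, we obtain
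\[
\int_\DD\frac{|\nb\rho|^2}{1+\rho}+\int_\DD\rho\big(\rho-\log(1+\rho)\big)\le\int_\DD gY'(\rho)+8\pi NY(\rho_0)\le CL^9k^3 .
\]
Together with $\rho\le2K$, this gives $\|\nb\rho\|_{L^2}\le k^3$ and $\|\rho\|_{L^3}\le CL^5k^{5/3}$.

All $\psi^i$ are supported in $\{|\zeta|\le0.3\}$, and $\sum\ga_i^*=0$. By the symmetry, we thus have
\begin{equation}\label{multipole}
\bb-\cK\rho=-4N\zeta/|\zeta|^2+O\big(N\Gamma(0.3/|\zeta|)^k\big)\quad\text{for }|\zeta|\ge\tfrac12 .
\end{equation}
Since $|\cK\rho|\le C\|\rho\|_{L^3}$, it follows that $|\bb|\le V:=k^{7/4}$ for $\frac12\le|\zeta|\le1$.

Let $0\le\chi_2\le1$ be smooth and radial, positive exactly for $|\zeta|>\frac12$, and equal to $1$ for $|\zeta|\ge\frac58$. For a large constant $C$, the function $CV\chi_2^{-2}$ is a supersolution in $\frac12<|\zeta|<1$. It is infinite on the inner circle and has zero normal derivative on $\pd\DD$. By comparison,
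\begin{equation}\label{KO}
\rho\le CV\quad\text{for }\tfrac58\le|\zeta|\le1 .
\end{equation}

\emph{Step 3: asymptotic radial symmetry.} Let $\rho'=\rho-\av\rho$ and $\bb'=\bb-\av\bb$, and let $\|\cdot\|$ be the $L^2$-norm. Put $m=k^{1/8}$ and $\xi=|\zeta|^m\chi_3$, where $\chi_3$ is a radial cut-off equal to $0$ for $|\zeta|\le\frac58$ and to $1$ for $|\zeta|\ge\frac34$. Below, $\varsigma$ stands for any quantity bounded by $k^C(3/4)^m$.

We test $\div\JJ=0$ with $\xi^2\rho'$, which vanishes on $\pd\DD$ and has zero angular mean. This gives
\[
\int\nb\rho'\cdot\nb(\xi^2\rho')=\int(\rho'\bb+\av\rho\bb')\cdot\nb(\xi^2\rho').
\]
The term containing $\rho'\bb$ equals $\int\rho'^2(\xi\bb\cdot\nb\xi-\frac12\xi^2\rho)$. By \eqref{KO}, the number $I=\|\xi\nb\rho'\|$ therefore satisfies
\begin{equation}\label{SV}
I^2\le C\big(\|\rho'\nb\xi\|^2+V\|\xi\rho'\|\,\|\rho'\nb\xi\|+V^2\|\xi\bb'\|^2\big).
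\end{equation}

Only nonzero multiples of $k$ occur as angular frequencies of $\rho'$. Hence
\[
\|\xi\rho'\|\le I/k,\qquad\|\rho'\nb\xi\|\le2mI/k+\varsigma .
\]
The logarithmic potential $\varpi$ of $\rho'$ has the same frequencies and decays like $|\zeta|^{-k}$. It satisfies
\[
\int_{\R^2}|\zeta|^{2m}|\nb\varpi|^2=2m^2\int_{\R^2}|\zeta|^{2m-2}\varpi^2-\int_\DD|\zeta|^{2m}\rho'\varpi
\]
and $k\||\zeta|^{m-1}\varpi\|\le\||\zeta|^m\nb\varpi\|$. Thus $\||\zeta|^m\nb\varpi\|\le Ck^{-1}\||\zeta|^m\rho'\|$. With \eqref{multipole}, we get
\[
\|\xi\bb'\|_{L^2(\R^2)}\le CI/k^2+\varsigma .
\]
Because $Vm=o(k^2)$, the inequality \eqref{SV} now yields $I\le\varsigma$.

We have $\xi\ge(7/8)^m$ for $|\zeta|\ge\frac78$. So the $H^1$-norm of $\rho'$ and the $L^2$-norm of $\bb'$ over that set are negligible. Then the divergence-free field $\JJ-\av\JJ$ is negligible in $L^2(\frac78<|\zeta|<1)$, and its normal trace is negligible in $H^{-1/2}(\pd\DD)$.
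\end{proof}

\section{A state that gains momentum}\label{Sec6}

\subsection{The axisymmetric part}

Let $\theta$ be the polar angle and $\mu=\cos\theta$. For $f=-Z'(\mu)$ and $v=-(Z/\sin\theta)e_\theta$, we have $\div v=-f$, and the equation $-\De f+\div(fv)-2f-2B=0$ becomes
\begin{equation}\label{Ric}
Q''=2B,\qquad\text{where }Q:=(1-\mu^2)Z'+2\mu Z-\tfrac12Z^2 .
\end{equation}
A sink of strength $8\pi$ at the south pole corresponds to $Z(-1)=-4$.

\begin{lemma}\label{ode}
Let $\frac12\le\mu_0<1$, $q\in\R$, and $\kappa\ge0$. There is a unique pair $(Z,B)\in C^\infty[-1,\mu_0]\times\R$ solving \eqref{Ric} with
\[
Z(-1)=-4,\qquad Z(\mu_0)=-q,\qquad Z'(\mu_0)=\kappa,
\]
and it depends continuously on $(q,\kappa)$. Let $D=(1-\mu_0^2)Z''(\mu_0)$ and $M\ge\max\{1,|q|\}$. Then, with absolute constants $C_1\ge1$ and $C$, the following hold:
\begin{enumerate}[(i)]
\item if $\kappa>C_1M$ then $D\ge0$, and if $\kappa\le C_1M$ then $|D|\le CM^2$;
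\item $|B|\le C(M^2+M\kappa+|D|)$ and $\sup|Z'|\le\big(M+\kappa+|D|+(1-\mu_0)^{-1}\big)^C$.
\end{enumerate}
\end{lemma}

\begin{proof}
The data force $Q(-1)=0$ and determine $Q(\mu_0)$. So we must have
\[
Q=(1+\mu)\big(\alpha+B(\mu-\mu_0)\big),\qquad(1+\mu_0)\alpha=(1-\mu_0^2)\kappa-2\mu_0q-\tfrac12q^2 .
\]
With $Z=-2(1-\mu^2)y'/y$, the problem is equivalent to finding $B$ and $y$, with $y>0$ on $(-1,\mu_0]$, such that
\[
-y''-\alpha Wy=-B(\mu_0-\mu)Wy,\qquad y(-1)=0,\qquad2(1-\mu_0^2)y'(\mu_0)=qy(\mu_0),
\]
where $W=\frac12(1+\mu)^{-1}(1-\mu)^{-2}$. That is, $-B$ is the principal eigenvalue of this Sturm--Liouville problem. The eigenvalue exists, since the terms without derivatives in the Rayleigh quotient are compact on $\{y\in H^1:y(-1)=0\}$. It is concave in $(\alpha,q)$, hence continuous. The eigenfunction is the Frobenius solution that is analytic at $-1$ and has a simple zero there. This proves the first assertion.

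We have $\alpha\ge-CM^2$, so a fixed test function supported in $(-\frac12,0)$ gives $B\ge-CM^2$. The function $f=-Z'$ satisfies
\[
-(1-\mu^2)f''+(2\mu+Z)f'=f^2+2f+2B .
\]
At a minimum of $f$ in $[-1,\mu_0)$ the left side is nonpositive, so that $f\ge-C_1M$ there. Hence $Z'\le M':=\max\{\kappa,C_1M\}$. By the boundary values, $|Z|\le CM'$.

If $\kappa>C_1M$, then $f$ attains its minimum at $\mu_0$, and so $D\ge0$. If $\kappa\le C_1M$, then $\alpha=O(M^2)$, and an integration by parts gives $\int_{-1}^{\mu_0}Q=O(M^2)$. Hence $B=O(M^2)$. Now (i) and the first bound in (ii) follow from the identity
\[
\alpha+(1+\mu_0)B=Q'(\mu_0)=D-2q+q\kappa .
\]

It remains to bound $f$ at a point $\mu_1$ where it is maximal. If $\mu_1\ge-1+1/M'$, we use the definition of $Q$. Otherwise $Z(\mu_1)\le-3$ and $(1-\mu_1^2)Z''(\mu_1)=0$, and we use $Q'(\mu_1)=Z(\mu_1)(2+f(\mu_1))$.
\end{proof}

\subsection{Matching}

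Let $\eta=k^{-A}$, where $A\ge1$ is fixed, and use the stereographic coordinate $\zeta=\eta^{-1}\tan(\theta/2)e^{i\phi}$. The metric of $S^2$ is $\Lambda|d\zeta|^2$, with $\Lambda=4\eta^2(1+\eta^2|\zeta|^2)^{-2}$. We identify $\DD$ with a cap $\{\mu>\mu_0\}$ of diameter $O(\eta)$.

Let $e_1,\dots,e_N$ be the points $\zeta_i$, let $e_0$ be the south pole, and put $\ga_0^*=0$. By symmetry, $\sum_{i\ge1}e_i=-m_0e_0$ with $m_0>0$. So Section \ref{Sec4} applies to these points.

\begin{proposition}\label{gain}
There is an absolute constant $C_0$ such that the following holds for $A\ge C_0$ and all large $k$. The component of $\{\|\cR\|_*<k^{C_0}\eta^{1/5}\}$ that contains the irrotational states also contains a state $S^*=(f^*,B^*,\ga^*,a^*)$ with
\[
\sum_{i=1}^Na_i^*\ge\eta^{-2},\qquad\eta^2|a_i^*|+\eta|\nb\varphi^*(e_i)|\le k^{C_0}\quad(1\le i\le N).
\]
\end{proposition}

\begin{proof}
In this proof, exponents denoted by $C$ are independent of $A$. Let $\Lambda_1\asymp\eta^2$ be the value of $\Lambda$ on $\pd\DD$. For $|q|\le k^3$ and $\rho_0\ge0$, apply Lemma \ref{ode} with $M=2k^3$ and the data
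\[
q'=q-\frac{f_*}{2\pi}\int_\DD\Lambda\,d\zeta,\qquad\kappa=\frac{\rho_0}{\Lambda_1}-f_* .
\]
By (i), we always have $D\ge-k^7$, and $D\le k^7$ if $\rho_0\le\Lambda_1$. Therefore
\[
\beta(q,\rho_0)=\Lambda_1(D-k^7)_+/\rho_0,\qquad\beta(q,0)=0,
\]
is continuous. Let $\mathcal C$ be the set given by Proposition \ref{disc} for this $\beta$.

For $(\tau,\rho)\in\mathcal C$, let $(Z,B,D)$ correspond to $(q[\rho],\rho_0)$, and define
\[
f=f_*-\rho/\Lambda\ \text{ in }\DD,\qquad f=-Z'(\mu)\ \text{ in }S^2\setminus\DD .
\]
This function is Lipschitz, and its integral is $-2\pi(q'+4N)+2\pi(q'-4)=4\pi f_*$. Hence $S=(f,B,\ga^*,a)$ is a state for every $a$.

By \eqref{current}, we have $|j_0|\le k^4$ and $j_0/\Lambda_1=q\rho_0/\Lambda_1+(D-k^7)_+$. Together with Lemma \ref{ode} (ii), this gives
\begin{equation}\label{poly}
|j_0/\Lambda_1-D-q'\kappa|\le k^C,\qquad|B|\le k^C\eta^{-2},\qquad\sup|f|\le(k/\eta)^C .
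\end{equation}

Let $\tilde v$ be the vector field in the $\zeta$-plane that defines the same one-form as $v_S$. It vanishes at infinity, so it is determined by its divergence and curl:
\[
\tilde v=-\cK(\Lambda f)-8\pi\sum_{i\ge1}T_{\ga_i^*}\cK\delta_{\zeta_i}.
\]
A radial density outside $\DD$ induces no field in $\DD$. It follows that $\|\tilde v-\bb\|_{L^{5/3}(\DD)}$ is at most $CN\eta^2$ plus a negligible term. In the same way, $\nb_\zeta\varphi=\cK\rho$ in $\DD$, and so $|\nb\varphi(e_i)|\le CK/\eta$ for $i\ge1$. Outside $\DD$, we have $\tilde v-\av{\tilde v}=\bb-\av\bb$ and $\av{v_S}=-(Z/\sin\theta)e_\theta$.

We now estimate the residual. Let $\|\xi\|_{W^{1,5/2}(S^2)}\le1$. Then $|\xi|\le C$, and
\begin{equation}\label{osc}
\operatorname{osc}_\DD\xi+\|\nb_\zeta\xi\|_{L^{5/2}(\DD,d\zeta)}\le C\eta^{1/5}.
\end{equation}
Outside $\DD$ we may replace $v_S$ by $\av{v_S}$, by Proposition \ref{disc}, \eqref{poly}, and the conformal invariance of the $L^2$-norm. Integrating by parts, we obtain, up to a negligible error,
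\[
\int_{S^2\setminus\DD}\big[(\nb f-fv_S)\cdot\nb\xi-2(f+B)\xi\big]=-8\pi f(e_0)\xi(e_0)-(D+q'\kappa)\int_{\pd\DD}\xi\,d\phi .
\]
In $\DD$, the function $\Lambda^{-1}-\Lambda_1^{-1}$ is bounded in $C^1$. Thus $\nb_\zeta f-f\tilde v$ differs from $\JJ/\Lambda_1$ by at most $k^C$ in $L^{5/3}(\DD,d\zeta)$. By \eqref{osc} and Proposition \ref{disc},
\[
\int_\DD(\nb f-fv_S)\cdot\nb\xi\,d\si=\frac{j_0}{\Lambda_1}\int_{\pd\DD}\xi\,d\phi-\frac1{\Lambda_1}\int_\DD\xi\div\JJ\,d\zeta+O(k^C\eta^{1/5}).
\]

Let $g_i=L^8k^2/2$ for the two innermost points of each nozzle, and $g_i=0$ for the others. We choose $a_0=8\pi f(e_0)$ and
\[
a_i=\frac1{\Lambda_1}\Big(\tau g_i-8\pi\int_\DD\rho\psi^i\,d\zeta\Big)+\frac{\tilde a}N\qquad(i\ge1),
\]
where
\[
\tilde a=2\pi(D+q'\kappa-j_0/\Lambda_1)+2\int_\DD(f+B)\,d\si=O(k^C).
\]
Each term of $\div\JJ$ in \eqref{current} is supported within distance $2d$ of the points to which it has been assigned, and $d$ is negligible. The remaining terms are of size $k^C$, so by \eqref{osc} they can be moved within $\DD$ at a cost $k^C\eta^{1/5}$. We conclude that $\|\cR(S)\|_*<k^C\eta^{1/5}$.

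The state $S$ depends continuously on $(\tau,\rho)\in\mathcal C$. At $(0,0)$, uniqueness in Lemma \ref{ode} gives $Z=-4-f_*(1+\mu)$. Then $S$ differs from an irrotational state only in $a$, and $\|\cR\|_*$ is convex on the segment that joins the two. At $\tau=1$ we have
\[
\sum_{i\ge1}a_i\ge\Lambda_1^{-1}(L^8k^3-16\pi NK)-k^C\ge\eta^{-2},
\]
provided that $A\ge C_0$ with $C_0$ large. We take this state as $S^*$.
\end{proof}

\section{Proofs of Theorems \ref{th1}, \ref{th2}, and \ref{th3}}\label{Sec7}

\begin{proof}[Proof of Theorem \ref{th2}]
We keep the setting of Proposition \ref{gain} and verify \eqref{mean}. We identify $\ga$ with $(\ga_1,\dots,\ga_N)\in\R^N$, since $\ga_0=-\sum_{i\ge1}\ga_i$. Let $0<\vartheta<\frac12$ and $\mathbf 1=(1,\dots,1)$. The matrix
\[
\Sigma=\frac1{1-2\vartheta}\Big[\mathbf 1\otimes\mathbf 1+2\vartheta\big(|\ga^*|^2I-\ga^*\otimes\ga^*\big)\Big]
\]
is positive semidefinite, so $\Sigma=\sum_{l=1}^Nz_l\otimes z_l$ for some $z_l\in\R^N$. We use the following states:
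\begin{itemize}
\item $S^*$, with weight $\vartheta$;
\item the irrotational state with $\ga=-\ga^*$, with weight $\vartheta$;
\item the $2N$ irrotational states with $\ga=\pm\sqrt Nz_l$, each with weight $(1-2\vartheta)/(2N)$.
\end{itemize}
Denote weighted means by a bar. For $i,j\ge1$ with $i\ne j$, we have
\[
\overline{\ga_i}=0,\qquad\overline{\ga_i\ga_j}=1,\qquad\overline{\ga_i^2}=1+2\vartheta|\ga^*|^2,\qquad\overline{\ga_i\ga_0}=-N-2\vartheta|\ga^*|^2 .
\]
Since $T_{\ga_i}T_{\ga_j}X=(1-\ga_i\ga_j)X-(\ga_i+\ga_j)X^\perp$, the interactions among $e_1,\dots,e_N$ cancel exactly in the mean. Thus for $i\ge1$,
\begin{align*}
\overline\Phi_i&=\alpha_ie_i+8\pi\vartheta\,T_{\ga_i^*}\nb\varphi^*(e_i)+8\pi(1-\overline{\ga_i\ga_0})\nb G_0(e_i),\\
\alpha_i&:=\vartheta a_i^*+8\pi(1-\vartheta)f_*-32\pi\vartheta|\ga^*|^2 .
\end{align*}

The sum $\sum\alpha_i$ is affine in $\vartheta$. Its value at $0$ is $8\pi Nf_*<0$. Since $|\ga^*|^2=Nk^4$, its slope is at least $\eta^{-2}/2$ if $A\ge4$. We choose $\vartheta$ so that $\sum\alpha_i=0$, and then $\vartheta\le k^3\eta^2$.

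By Proposition \ref{gain} and the bound $|\nb G_0(e_i)|\le C\eta$, we have $|\alpha_i|\le k^C$ and $|\overline\Phi_i-\alpha_ie_i|\le k^C\eta$. The points $e_1,\dots,e_N$ lie in a cap of diameter $O(\eta)$. Hence
\[
\Big\|\sum_{i=1}^N\overline\Phi_i\delta_{e_i}\Big\|_*<k^{C_2}\eta^{1/5}
\]
with an absolute constant $C_2\ge C_0$.

Take $A=5(C_2+1)$. Then the hypotheses of Proposition \ref{glue} hold with $1/k$ in place of $\e$. We fix $k$ large and apply Proposition \ref{glue} and Lemma \ref{force}. For all small $w$, we obtain $u,p,F$ satisfying (i), (ii), and $\|F\|_{L^{3/2,\infty}}\le C/k\le\e$.

Finally, $|u|\ge cw^{-2}|x|^{-1}$ on a cone of aperture $w$. Therefore $\|u\|_{L^{3,\infty}(B_R(0))}\ge c'w^{-4/3}$ for every $R>0$. This exceeds $H$ if $w$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
For $\Om=\R^3$, we use Theorem \ref{th2} with $\cc=0$. In general, choose $R$ with $\R^3\setminus\Om\subset B_R(0)$, and translate such a solution $(u,p,F)$ so that its singular point $x_0$ satisfies $|x_0|>4R$. On $B_{3R}(0)$ we can write $u=\curl\mathbf A$, with $\|\mathbf A\|_{C^2}\to0$ as $|x_0|\to\infty$. Put
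\[
\tilde u=u-\curl\big(\chi(|x|/R)\mathbf A\big),\qquad\tilde F=F+\tilde u\otimes\tilde u-u\otimes u-\nb(\tilde u-u).
\]
Then $\tilde u$ vanishes near $\pd\Om$, equals $u$ near $x_0$, and solves \eqref{NS} with $\tilde F$. Moreover, $\|\tilde F-F\|_{L^{3/2}}\to0$ as $|x_0|\to\infty$. This proves the existence statement, and the pointwise bounds follow from (i) of Theorem \ref{th2}. If $\e\le\e_0$ and $H>C\e_0$, then $\tilde u$ differs from the solution in \eqref{KYest}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th3}]
We use the Stokes theory of \cite{KY}. For $\frac43<q<4$, $1\le r\le\infty$, and $G\in L^{q,r}(\Om)$, there is a unique divergence-free field $\mathcal SG\in L^{4q/(4-q),r}$ with gradient in $L^{q,r}$ and zero trace such that $\int(\nb\mathcal SG-G):\nb\phi=0$ for all divergence-free test fields $\phi$. The operator $\mathcal S$ is bounded and independent of $(q,r)$. The operator $\mathcal P=\nb\mathcal S$ is a projection, which is orthogonal in $L^2$.

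Let $\mathcal BG=\mathcal P(\mathcal SG\otimes\bb)$. Then $v$ is a weak solution of \eqref{LS} if and only if $v=\mathcal SG$ for some $G\in L^{2,\infty}$ with
\[
G-\mathcal BG=-\mathcal PF .
\]
By H\"older's inequality in Lorentz spaces, the norm of $\mathcal B$ on $L^{3/2}$ and on $L^3$ is at most $b:=C(1+\|\bb\|_{L^{4,\infty}})$. Since $\div\bb=0$, it is skew-adjoint on $L^2$; see \cite[Lemma 3.6]{KT}.

The Riesz--Thorin theorem gives $\|e^{t\mathcal B}\|_{L^q\to L^q}\le e^{t/2}$ for $t\ge0$ and $|q-2|\le\delta:=c/b$. Hence
\[
\mathcal T=(I-\mathcal B)^{-1}=\int_0^\infty e^{-t}e^{t\mathcal B}\,dt
\]
exists on $L^{2-\delta}+L^{2+\delta}\supset L^{2,\infty}$ and has norm at most $2$ on $L^{2\pm\delta}$. Splitting $G$ at height $\lambda$, we obtain
\[
\lambda^2|\{|\mathcal TG|>\lambda\}|\le C\lambda^\delta\int_{|G|>\lambda}|G|^{2-\delta}+C\lambda^{-\delta}\int_{|G|\le\lambda}|G|^{2+\delta}\le\frac C\delta\|G\|_{L^{2,\infty}}^2 .
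\]
This proves (i).

Applying (i) with $\bb=u$, we see that every weak solution of \eqref{NS} satisfies $\|u\|_{X^{4,\infty}}\le C\|F\|_{L^{2,\infty}}$, provided that $\|F\|_{L^{2,\infty}}\le1$. For two solutions, the Stokes estimate then gives
\[
\|u_1-u_2\|_{X^{4,\infty}}\le C\|F\|_{L^{2,\infty}}\|u_1-u_2\|_{X^{4,\infty}} .
\]
So they coincide if $F$ is small. Existence is given by \eqref{KYest}, and (ii) follows.
\end{proof}

\end{document}
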